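\documentclass[reqno,12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\def\smallsection#1{\smallskip\noindent\textbf{#1}.}
\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\BB}{{\mathbb B}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\sA}{{\mathsf A}}
\newcommand{\sB}{{\mathsf B}}
\newcommand{\sT}{{\mathsf T}}
\newcommand{\sg}{{\mathsf g}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
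\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\osc}{osc}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\numberwithin{equation}{section}

\title{The fractal Weyl exponent of a generic hyperbolic flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the order of growth of the number of Pollicott--Ruelle
resonances in a strip for a generic $C^\infty$ Anosov flow in any dimension,
and more generally for a generic flow on a locally maximal hyperbolic set.
The order is $1+\delta$, where $\delta$ is a Kaplan--Yorke dimension formed
from the stable and unstable Lyapunov exponents merged into a single list.
The upper bound holds for every flow.
\end{abstract}

\maketitle

\addtocounter{section}{1}

In this paper we count the Pollicott--Ruelle resonances of a smooth hyperbolic
flow in a horizontal strip, and find the exact exponent for a generic flow.

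Let $X$ be a compact manifold of dimension $n=d+1$ and fix an open set
$U\subset X$. Let $\cV$ be the set of $C^\infty$ vector fields $V$, with flow
$\varphi_t$, for which $K=K_V:=\bigcap_t\varphi_t(\overline U)$ lies in $U$,
contains no zero of $V$, has positive topological entropy, and is hyperbolic,
with stable and unstable bundles $E_s,E_u$ of constant ranks $d_s,d_u$. The set
$\cV$ is open. For $U=X$ it is the set of Anosov vector fields. The resonances
are the zeros of the entire function \cite{GLP,DZ,DG} given for
$\Im\lambda\gg1$ by
\begin{equation}\label{e:D}
D_V(\lambda)=\exp\bigg(-\sum_{\gamma}
\frac{T_\gamma^\#e^{i\lambda T_\gamma}}{T_\gamma|\det(I-\mathcal P_\gamma)|}\bigg),
\qquad \mathcal P_\gamma=d\varphi_{-T_\gamma}|_{E_s\oplus E_u}.
\end{equation}
Here $\gamma$ runs over closed orbits in $K$, with period $T_\gamma$ and
primitive period $T^\#_\gamma$. Let $N_A(E)$ be the number of resonances, with
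multiplicity, in $\{\Im\lambda>-A,\ |\Re\lambda|<E\}$.

For an ergodic invariant probability measure $\mu$ on $K$, with entropy $h(\mu)$,
let $\chi_1\le\dots\le\chi_d$ be the absolute values of the nonzero Lyapunov
exponents, \emph{stable and unstable together}. Put
\[
\chi(\mu,s):=\chi_1+\dots+\chi_k+(s-k)\chi_{k+1},\qquad k=\lfloor s\rfloor,
\quad 0\le s<d,
\]
and define $\delta(\mu)$ and $\delta(V)$ by
\begin{equation}\label{e:delta}
\chi(\mu,\delta(\mu))=h(\mu),\qquad \delta(V):=\max_\mu\delta(\mu).
\end{equation}
The maximum exists and lies in $(0,d-1]$, see Lemma~\ref{l:pressure}. Finally,
let $\chi^s(\mu)$ be the sum of the absolute values of the stable exponents.

\medskip\noindent
\textbf{Theorem.} {\em
\textup{1.} For every $V\in\cV$ and all $A,\eps>0$, the number of resonances
with $\Im\lambda>-A$ and $|\Re\lambda-E|\le1$ is
$\mathcal O(|E|^{\delta(V)+\eps})$ as $|E|\to\infty$.

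\textup{2.} For $V$ in a residual subset of $\cV$, in the $C^\infty$ topology,
\begin{equation}\label{e:main}
\limsup_{E\to\infty}\frac{\log N_A(E)}{\log E}=1+\delta(V)
\end{equation}
whenever $A>\chi^s(\mu)-\frac12h(\mu)$ for some ergodic $\mu$ with
$\delta(\mu)=\delta(V)$.}

\medskip

For Anosov flows, the SRB measures of $V$ and $-V$ show that
$\delta(V)\ge\max(d_s,d_u)$. Thus the exponent in \eqref{e:main} is at least
$(n+1)/2$, and it equals $2$ when $n=3$. It can be fractional even though $K=X$.
For the suspension of an automorphism of $\mathbb T^4$ with exponents
$\pm a,\pm b$, $0<a<b$, we have $\delta=3-a/b$, and generic nearby flows have
exponent close to $4-a/b$. For a fractal basic set in dimension three,
$\delta(V)$ is the larger of the dimensions of the stable and unstable slices
of $K$, see \cite{MM}. When these agree, $\dim K=2\delta+1$ and $1+\delta$ is the
exponent of the fractal Weyl law conjectured by Lu--Sridhar--Zworski \cite{LSZ}.

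Lower bounds on $N_A$ were the motivation of Dyatlov--Zworski \cite{DZ}, who
approached them through a trace formula. That approach was carried out by
Jin--Zworski \cite{JZ} and Jin--Tao \cite{JT}. It gives, for each $s<1$, a strip
with $N_A(E)\ge cE^s$ for large $E$. Polynomial upper bounds begin with
Faure--Sj\"ostrand \cite{FS}. In a unit window, Faure--Tsujii \cite{FT1} obtained
$\mathcal O(E^{d/(1+\beta)})$ for Anosov flows, where $\beta$ is the H\"older
exponent of $E_s\oplus E_u$. For contact flows the bound $\mathcal O(E^{d/2})$ is
due to Datchev--Dyatlov--Zworski \cite{DDZ}, and it is attained when the spectrum
has a band structure \cite{FT2}.

For fractal trapped sets, upper bounds go back to Sj\"ostrand \cite{Sj}; see
\cite{GLZ,AFW} for dynamical settings close to ours. A matching lower bound was
proved by Nonnenmacher--Zworski \cite{NZ} for the explicitly solvable Walsh
model, and Nonnenmacher \cite[\S6.1.2]{No} suggested that genericity might be
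needed in general. We know of no published lower bound with a fractal exponent
for a smooth flow, nor of an earlier appearance of \eqref{e:delta} in this
problem.

Here is why the two lists of exponents merge. Take two orbits which travel
together for a time $t$, and exchange their futures. At frequency $E$ the exchange
goes undetected if the sum of the travel times changes by $\mathcal O(1/E)$. For
a generic flow this requires the unstable separation at the start and the stable
separation at the end both to be $\mathcal O(1/E)$. For $\mu$-typical orbits the
probability of such an encounter should be
\begin{equation}\label{e:heur}
e^{-h(\mu)t}\prod_{i=1}^d\min(1,e^{\chi_it}/E),
\end{equation}
and the maximum of \eqref{e:heur} over $t$ is $E^{-\delta(\mu)}$. So the flow
should distinguish $E^{\delta}$ states. For the upper bound we turn this into a
partition of pairs (past, future) into $E^{\delta+\eps}$ product sets.

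The lower bound needs eigenvalues rather than singular values. We first allow
absorption. It confines the dynamics to a subsystem of very long period, and lets
us insert an arbitrary small matrix once per period. If that matrix is a partial
inverse of the propagator, then the determinant is exponentially large in
$E^{\delta-\eps}$. We then remove the absorption using the maximum principle. An
absorbing weight is the centre of an analytic disc bounded by weights of modulus
one, and at frequency $E$ such weights come from time changes of size $1/E$.

\medskip\noindent\textbf{Remarks}. (i) Part 2 fails for some flows: the constant
suspension of a toral automorphism has $N_A(E)=\mathcal O(E)$. The theorem gives
no lower bound for any specified flow, such as the geodesic flow of a convex
co-compact hyperbolic surface. We also do not prove that the upper limit in
\eqref{e:main} is a limit.

\noindent(ii) For a convex co-compact hyperbolic surface the threshold
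$\chi^s-h/2$ equals $1-\delta/2$. It corresponds to the line $\Re s=\delta/2$ in
the conjecture of Jakobson--Naud \cite{JN}.

\noindent(iii) Several tools are borrowed. The reduction to hyperbolic maps in
cross coordinates follows Rugh \cite{Ru}, see also \cite{Je}, and our spaces are
a simple version of those of Baladi--Tsujii \cite{BT}. The singular value function
and random translations come from the dimension theory of self-affine sets
\cite{Fa,JPS}. The horseshoes are those of Katok \cite{Kat}, with exponents
controlled as in \cite{Kal,ACW}. Subharmonicity was used for generic lower bounds
by Christiansen--Hislop \cite{CH} and Bandtlow--Naud \cite{BN}. The analytic discs
are those in Harris's proof of the Russo--Dye theorem \cite{Ha}.

\smallsection{Organization of the paper}
In \S\ref{s:prelim} we write $D_V$ as a Fredholm determinant and state the facts
from dynamics and complex analysis which are proved in the appendices. The upper
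bound on $D_V$ is in \S\ref{s:upper}, and the absorbing model is in
\S\ref{s:model}. In \S\ref{s:proof} we remove the absorption and prove the theorem.

\smallsection{Notation}
On $\RR^{d_s}\times\RR^{d_u}$ we use the norm $|(x,y)|=\max(|x|,|y|)$, with
closed unit ball $\BB=\BB^s\times\BB^u$. We write $a\asymp b$ if $a/b$ is bounded
above and below by positive constants, $\|\cdot\|_{\tr}$ for the trace norm, and
$\osc_{\cX}$ for the oscillation of a function on $\cX$.

\section{Preliminaries}\label{s:prelim}

We fix $V_0\in\cV$. All choices below are made for $V_0$ and are then used for
nearby $V$. Each estimate involves finitely many derivatives, so it is uniform in
a small $C^M$ neighbourhood of $V_0$ when $M$ is large enough.

\subsection{Dynamical systems}\label{s:dyn}
As in \cite{Bo}, choose a finite disjoint union $\Sigma$ of closed discs
transversal to $V_0$, an open set $\Sigma'\Subset\operatorname{int}\Sigma$, and
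$0<t_0<t_1$ with the following properties. Returns to $\Sigma$ take time more
than $t_0$, and an orbit near $K$ meets $\Sigma'$ in every open time interval of
length $t_1$. Fix coordinates on the discs, and fix
$\psi\in C_c^\infty(\operatorname{int}\Sigma;[0,1])$ equal to $1$ near
$\overline{\Sigma'}$.

Take continuous inner products on $E_s$ and $E_u$ which are strictly contracted,
respectively expanded, by $d\varphi_t$ for all $t>0$. A \emph{chart} centred at
$z\in K_{V_0}\cap\supp\psi$ is an affine map $(x,y)\mapsto z+r_*(I_sx+I_uy)$ into
$\Sigma$. Here $I_s,I_u$ are isometries onto $E_s(z),E_u(z)$ followed by the
projection to $T_z\Sigma$ along $V_0$. A \emph{step} from one chart to another is
a branch of the Poincar\'e map, of duration at most $5t_1$, which takes some point
of $\eps_0\BB$ to a point of $\eps_0\BB$.

If $r_*$ and $\eps_0$ are small, then every step $F$ has a \emph{cross form}
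\begin{equation}\label{e:cross}
F\big(x,\sB(x,y')\big)=\big(\sA(x,y'),y'\big).
\end{equation}
The map $(\sA,\sB)$ is defined on $3\BB$, preserves $\BB$ and $3\BB$, and has
uniformly bounded derivatives. The norms of $\partial_x\sA$ and
$\partial_{y'}\sB$ are bounded by a fixed constant less than $1$, and those of
$\partial_{y'}\sA$ and $\partial_x\sB$ are as small as we wish. Fix
$\kappa\in(\frac12,1)$ larger than the sum of these two bounds.

A \emph{chain} is a sequence of consecutive steps. An orbit \emph{follows} it if
it passes along these steps through points $z_i=(x_i,y_i)\in\BB$ of the successive
charts. A \emph{terminal graph} is a $\kappa$-Lipschitz map
$\sg:3\BB^s\to\RR^{d_u}$ with $\sg(\BB^s)\subset\BB^u$ and with $C^2$ norm below
a fixed large constant.

\begin{lemm}\label{l:chain}
Given a chain of $k$ steps, $x\in\BB^s$ and a terminal graph $\sg$, exactly one
orbit segment follows the chain and satisfies $x_0=x$, $y_k=\sg(x_k)$. Denote its
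points by $z_i(x,\sg)$ and its duration by $\sT(x,\sg)$. The following holds with
constants independent of the chain.

\textup{1.} For constant $\sg\equiv y'$ put $\sA=x_k$, $\sB=y_0$. As functions of
$(x,y')$,
\[
|\partial^\alpha z_i|\le C_\alpha,\qquad
|\partial^\alpha\sT|+\big|\partial^\alpha\log|\det\partial_x\sA|\big|\le C_\alpha k .
\]
If small translations are inserted between the steps, the same bounds hold,
including for derivatives with respect to the translations.

\textup{2.} If only $x$ is changed, then the increments satisfy
$|\Delta z_i|=|\Delta x_i|$ and $|\Delta z_{i+1}|\le\kappa|\Delta z_i|$. If only
$\sg$ is changed, then $|\Delta z_i|=|\Delta y_i|$ and
$|\Delta z_i|\le\kappa|\Delta z_{i+1}|$.

\textup{3.} Put
$\Box f:=f(\tilde x,\tilde\sg)-f(\tilde x,\sg)-f(x,\tilde\sg)+f(x,\sg)$. Then
$|\Box z_i|\le C\mathsf m$ and $|\Box\sT|\le Ck\mathsf m$, where
\[
\mathsf m=\max_i|z_i(\tilde x,\sg)-z_i(x,\sg)|\,|z_i(x,\tilde\sg)-z_i(x,\sg)|
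+|z_k(\tilde x,\sg)-z_k(x,\sg)|\,\|\tilde\sg-\sg\|_{C^1}.
\]
\end{lemm}

Now let $k\to\infty$. A bi-infinite chain is followed by exactly one orbit, and
that orbit lies in $K_V$. For a forward infinite chain, the initial points form a
terminal graph $y=\sB_W(x)$. The durations, minus their values at $x=0$, converge
to a Lipschitz function $\sT_W(x)$. If $z\in K_V$ follows the chain, then the graph
is the local weak stable manifold of $z$ in the first chart, and $\sT_W$ is the
time lag between the graph and a strong stable manifold. Hence $W=(\sB_W,\sT_W)$
depends only on $z$ and on the first chart. We call it the \emph{leaf} of $z$. If
$\sg$ is the graph of the leaf in the $k$-th chart, then
\begin{equation}\label{e:leaf}
\sB_W(x)=y_0(x,\sg),\qquad \sT_W(x)=\sT(x,\sg)+\sT'(x_k(x,\sg)),
\end{equation}
where $\sT'$ has a uniformly bounded Lipschitz constant.

For $z\in K_V$, let $\sigma_1(z,t)\ge\dots\ge\sigma_d(z,t)$ be the singular values
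of $d\varphi_t(z)|_{E_s}$ and of $(d\varphi_t(z)|_{E_u})^{-1}$, listed together.
Put $\Phi^s_t(z):=\sigma_1\cdots\sigma_k\sigma_{k+1}^{s-k}$, where
$k=\lfloor s\rfloor$.

\begin{lemm}\label{l:pressure}
The maximum in \eqref{e:delta} exists and lies in $(0,d-1]$. Let
$\delta(V_0)<s<d$ and $\eps_1>0$. There is $c>0$ such that for each large integer
$T$ there is a finite set $\mathcal Z\subset K_{V_0}$ with
$\sum_{a\in\mathcal Z}\Phi_T^s(a)\le e^{-cT}$ and with the following property. If
$V$ is sufficiently $C^1$ close to $V_0$ and $z\in K_V$, then for some
$a\in\mathcal Z$ the $V$-orbit of $z$ and the $V_0$-orbit of $a$ are
$\eps_1$-close during $[0,T]$, and $\Phi^s_T(z)\le2\Phi^s_T(a)$.
\end{lemm}

In the next lemma $\chi^s_1\le\chi^s_2\le\cdots$ and
$\chi^u_1\le\chi^u_2\le\cdots$ are the absolute values of the stable and of the
unstable exponents of $\mu$.

\begin{lemm}\label{l:horse}
Let $\mu$ be ergodic for $V_0$ with $h=h(\mu)>0$, and let $\eps>0$. There are
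$T>1$ and finitely many orbit segments in $K$, indexed by an alphabet
$\cA\sqcup\{*\}$, such that every bi-infinite sequence $a$ of letters is shadowed
by a unique orbit in $K$. This orbit spends time $T+\mathcal O(\eps)$ on each
letter, and begins the letter $a_0$ at a point $z(a)$ in a fixed compact subset of
one disc of $\Sigma'$. Moreover:

\textup{1.} $\#\cA\ge e^{(h-\eps)T}$.

\textup{2.} On these orbits, and on their continuations for vector fields $C^1$
close to $V_0$, we have for all $k$ and $t\ge0$
\[
\|\wedge^kd\varphi_t|_{E_s}\|\ge ce^{-(\chi^s_1+\dots+\chi^s_k+\eps)t},\qquad
\|\wedge^k(d\varphi_t|_{E_u})^{-1}\|\ge ce^{-(\chi^u_1+\dots+\chi^u_k+\eps)t}.
\]

\textup{3.} There are $m_0,C$ with the following property. Suppose that $a$
contains the word $*^{m_0}$ between positions $-N$ and $N$, and that $z(a)$ is
within $e^{-CN}$ of $\varphi_t(z(a'))$, where $|t|\le2T/3$. Then $|t|<t_0$ and
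$a_i=a'_i$ for $|i|\le N$.
\end{lemm}

\subsection{Trace identities}\label{s:trace}
We regard $\BB$ as a subset of $\mathbb T^d=(\RR/2\pi\ZZ)^d$. A \emph{branch
operator} is composition with $F^{-1}$ followed by multiplication by a smooth
weight. Here $F$ has a cross form \eqref{e:cross} which is a contraction of $\BB$,
and the weight is supported where $(x,y')\in\operatorname{int}\BB$. Its matrix in
the Fourier basis, from $\zeta=(\xi,\eta)$ to $\zeta'=(\xi',\eta')$, is
\begin{equation}\label{e:entry}
(2\pi)^{-d}\int e^{i(\xi\cdot x+\eta\cdot\sB-\xi'\cdot\sA-\eta'\cdot y')}\,
\mathsf w(x,y')\,dx\,dy',\qquad \mathsf w=\text{weight}\cdot|\det\partial_x\sA|.
\end{equation}
The map $(x,y')\mapsto(x-\sA,\sB-y')$ embeds $\BB$ into $[-2,2]^d$. By Fourier
inversion, the sum of the diagonal entries is therefore the value of
$\text{weight}/|\det(I-dF^{-1})|$ at the fixed point of $F$. This number is the
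flat trace $\tr^\flat$. If $L$ is a finite matrix of finite sums of branch
operators, then so are its powers, and we put
$\det^\flat(I-wL):=\exp(-\sum_{j\ge1}w^j\tr^\flat L^j/j)$.

Choose finitely many charts $c$ and functions
$\psi_c,\tilde\psi_c\in C^\infty_c(\eps_0^2\BB;[0,1])$ in these charts, with
$\sum_c\psi_c=\psi$ near $K\cap\Sigma$ and $\tilde\psi_c=1$ on $\supp\psi_c$.
Extend $\psi$ and $\tilde\psi_c$ by zero to $X$. For $u=(u_c)$ define
\[
(L_\lambda u)_{c'}(z)=\psi_{c'}(z)\sum_c\sum_{t>0}e^{i\lambda t}
\prod_{0<t'<t}\big(1-\psi(\varphi_{-t'}z)\big)\,(\tilde\psi_cu_c)(\varphi_{-t}z).
\]
Only $t\le t_1$ contribute, so this is a finite matrix of sums of branch
operators attached to steps. For $\Im\lambda\gg1$ we have
\begin{equation}\label{e:identity}
D_V(\lambda)={\det}^\flat(I-L_\lambda).
\end{equation}
To see this, consider a closed orbit $\gamma$ in $K_V$. It enters
$\sum_j\tr^\flat L_\lambda^j/j$ once for each nonempty subset $S$ of its crossings
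of $\Sigma$. The contribution is the term of $\gamma$ in \eqref{e:D} multiplied by
$\prod_S\psi\prod_{S^c}(1-\psi)$. These products add up to $1$ over all subsets,
and the empty set gives $0$ because $\gamma$ meets $\Sigma'$.

\subsection{Anisotropic spaces}
Let $1<b\le\Lambda$ and $m\ge1$. Define the \emph{level} of $\zeta=(\xi,\eta)$ by
$\lev\zeta=0$ if $|\zeta|\le\Lambda$, and otherwise by
$\lev\zeta=\pm\lceil\log_b(|\zeta|/\Lambda)\rceil$, with the sign $+$ exactly when
$|\eta|\ge|\xi|$. Let $\cH$ be the space of vector-valued Fourier series with norm
$\|b^{m\lev\zeta}\hat u(\zeta)\|_{\ell^2}$, and let $\Pi_0$ be the projection onto
level $0$. For $L$ as above, split its Fourier matrix as
\begin{equation}\label{e:split}
L=\cN+L_0+\cR,
\end{equation}
where $\cN$ consists of the entries with $\lev\zeta'<\lev\zeta$, and
$L_0=\Pi_0L\Pi_0$. Put
\[
\mathsf p=\max(|\xi|,|\eta'|),\qquad \mathsf q=\max(|\xi'|,|\eta|),\qquad
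\mathsf f=\max(\mathsf p,\mathsf q).
\]

\begin{lemm}\label{l:split}
We have $\|\cN\|_{\cH}\le\|L\|_{L^2}/(b^m-1)$ and $\|L_0\|_{\cH}\le\|L\|_{L^2}$.
The trace norm of $\cR$ on $\cH$ is at most the sum of
$\mathsf f^{2m}|L(\zeta',\zeta)|$ over all entries with
\begin{equation}\label{e:forbidden}
\mathsf f>\Lambda,\qquad \mathsf p>\mathsf q/b .
\end{equation}
If this sum is finite, then for small $w$
\begin{equation}\label{e:fred}
{\det}^\flat(I-wL)={\det}_{\cH}\big(I-w(I-w\cN)^{-1}(L_0+\cR)\big).
\end{equation}
\end{lemm}

\begin{proof}
The part of $L$ which lowers the level by exactly $j$ has norm at most
$b^{-mj}\|L\|_{L^2}$ on $\cH$. This gives the first two bounds.

Suppose that $\mathsf f>\Lambda$ and $\mathsf p\le\mathsf q/b$. If
$\mathsf q=|\eta|$, then $\lev\zeta=\lceil\log_b(\mathsf q/\Lambda)\rceil\ge1$,
while either $\lev\zeta'\le0$ or $|\zeta'|=|\eta'|\le\mathsf q/b$. In both cases
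$\lev\zeta'<\lev\zeta$. The case $\mathsf q=|\xi'|$ is symmetric. So all entries of
$\cR$ satisfy \eqref{e:forbidden}, and on them the ratio of the two weights is at
most $\mathsf f^{2m}$.

The right side of \eqref{e:fred} equals $\exp(-\sum_jw^j\tr_\cH(L^j-\cN^j)/j)$.
The actions of $L$ on $L^2$ and on $\cH$ agree on $L^2\cap\cH$, so $L^j$ has the
same matrix on both spaces. Since $\cN^j$ has zero diagonal,
$\tr_\cH(L^j-\cN^j)=\tr^\flat L^j$.
\end{proof}

\subsection{Complex analysis}
The next two lemmas are proved in Appendix~\ref{a:complex}.

\begin{lemm}\label{l:zeros}
Let $0<R_0<R_1<R_2$ and $\log(R_1/R_0)/\log(R_2/R_0)<\theta<1$. Suppose that $F$
is holomorphic near $\{|w|\le R_2\}$ with $\log|F|\le Y$ there, $Y\ge0$, and has
$Z$ zeros in $\{|w|<R_2\}$. Suppose also that $|\log F|\le1$ on $\{|w|\le R_0\}$.
Then
\[
\max_{|w|\le R_1}\log|F|\le C(1+Z)^{1-\theta}(1+Z+Y)^\theta,
\]
where $C$ depends only on the radii and on $\theta$.
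\end{lemm}

\begin{lemm}\label{l:real}
Let $u\le0$ be subharmonic in the unit disc and let $\rho>0$ be small. If $u\le-1$
on a subset of $[-\rho,\rho]$ of measure at least $\rho$, then
$u\le-1+C/\log(1/\rho)$ on the disc of radius $\rho$, with $C$ absolute.
\end{lemm}

\section{Growth of the determinant}\label{s:upper}

The goal of this section is

\begin{prop}\label{p:upper}
For all $A,\eps>0$ there are $M$, $C$ and a $C^M$ neighbourhood of $V_0$ in which
\[
\log|D_V(\lambda)|\le C(2+|\lambda|)^{\delta(V_0)+\eps},\qquad |\Im\lambda|\le A .
\]
\end{prop}

\subsection{A partition into product sets}
The exponent comes from the following lemma.

\begin{lemm}\label{l:partition}
Let $\delta(V_0)<s<d$ and let $V$ be close to $V_0$. Fix a chart $c$, and let
$\mathcal W$ be the set of leaves of the points of $K_V\cap\eps_0\BB$ in it. For
$0<\rho<\frac12$, the set $\BB^s\times\mathcal W$ is a disjoint union of at most
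$C\rho^{-s}$ sets $\cX\times\cY$, with $\cX$ Borel, such that
\[
\sup_\cX|\sB_W-\sB_{\widetilde W}|\le\rho,\qquad
\osc_\cX(\sT_W-\sT_{\widetilde W})\le C\rho\log(1/\rho),\qquad W,\widetilde W\in\cY .
\]
\end{lemm}

\begin{proof}
Apply Lemma~\ref{l:pressure} with $\eps_1\ll\eps_0r_*$ and with $T$ large. In this
proof $C$ is independent of $T$, while $C_T$ may depend on it.

\noindent\textbf{Step 1}: types. To each $a\in\mathcal Z$ attach the chain centred
at the crossings of $\Sigma'$ by its orbit during $[t_1,T-t_1]$. For each leaf
choose a point $z$ defining it, and let $a_j\in\mathcal Z$ be assigned to
$\varphi_{(j-1)T}(z)$ by Lemma~\ref{l:pressure}. Then $z$ follows the infinite chain
which starts at $c$ and runs through the chains of $a_1,a_2,\dots$, linked by single
steps. These links are determined by $c$ and the $a_j$. Call the last chart of $a_j$
the $j$-th \emph{checkpoint}, and call $c$ checkpoint $0$.

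Let $\theta_j\in e^{-\mathbb N}$ be
$\sigma_{\lfloor s\rfloor+1}(\varphi_{(j-1)T}z,T)$ rounded down, so that
$e^{-CT}\le\theta_j\le1/e$. Let $p$ be the first index with
$\theta_1\cdots\theta_p\le\rho$. The \emph{type} of the leaf is
$(a_j,\theta_j)_{j\le p}$. Leaves of one type share the chain up to checkpoint $p$.
Each leaf $W$ gives a terminal graph there, and we write
$z_{[j]}(x,W)=(x_{[j]},y_{[j]})$ for the position at checkpoint $j$.

Fix a type and one point $z$ of that type. For fixed $W$ we have a map
$x_{[j-1]}\mapsto x_{[j]}$, and for fixed $x$ a map $y_{[j]}\mapsto y_{[j-1]}$. Both
are contractions defined on the unit ball, with $C^2$ norm at most $C_T$. Away from
the two ends of the chain, all orbits following it are exponentially close to that
of $z$. By contraction of cones, the tangent planes involved are exponentially close
to the stable and unstable planes of $z$. Hence, except for at most $C_T$ values of
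$j$, the singular values of the two differentials are at most $C$ times the
corresponding $\sigma_i=\sigma_i(\varphi_{(j-1)T}z,T)$.

Let $r>0$ be small depending on $T$. Up to a negligible quadratic error, each of the
two maps sends a set of diameter at most $r'\le r$ into an ellipsoid. So the images
can be cut into $n_j^s$, respectively $n_j^u$, sets of diameter at most
$\theta_jr'/2$, where
\begin{equation}\label{e:pieces}
n^s_jn^u_j\le C\prod_{i=1}^d\max(1,\sigma_i/\theta_j)\le C\Phi_T^s(a_j)\theta_j^{-s}.
\end{equation}
For the exceptional $j$ this holds with $C_T$ in place of $C$.

\noindent\textbf{Step 2}: subdivision. Put $r_j=r\theta_1\cdots\theta_j$ and
$r'_j=r\theta_{j+1}\cdots\theta_p$ for $0\le j\le p$. Then $r_jr_j'=rr_p=rr'_0$.
Consider the following conditions on a product $\cX\times\cY$, required for all
$x,\tilde x\in\cX$ and $W,\widetilde W\in\cY$:
\begin{gather*}
(S_j)\quad|z_{[j]}(x,W)-z_{[j]}(\tilde x,W)|\le r_j,\\
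(U_j)\quad|z_{[j]}(x,W)-z_{[j]}(x,\widetilde W)|\le r'_j .
\end{gather*}
Cut $\BB^s$ into sets of diameter at most $r$. Cut the leaves of our type into
classes whose terminal graphs are $(1-\kappa)r$-close in $C^1$. By Arzel\`a--Ascoli
this gives at most $C_T$ products, and they satisfy $(S_0)$ and $(U_p)$.

We impose the other conditions one at a time, in order of decreasing radius. Let $t$
be the radius of the next one. Between checkpoints $j-1$ and $j$, part 2 of
Lemma~\ref{l:chain} and the conditions already imposed bound the increments of $z_i$
by $e^{CT}\max(r_j,t)$ when $x$ changes, and by $e^{CT}\max(r'_j,t)$ when $W$
changes. All radii are at most $r$, and $r_jr_j'\le rt$. So
$\mathsf m\le e^{CT}rt$ in part 3 of that lemma. For small $r$ we get
\begin{equation}\label{e:box}
|\Box z_i|\le t/2\qquad\text{on }\cX\times\cY .
\end{equation}

Suppose that the next condition is $(S_j)$. Fix $W_0\in\cY$. Using $(S_{j-1})$, cut
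$\cX$ into $n_j^s$ sets on which $x_{[j]}(\cdot,W_0)$ varies by at most $r_j/2$. By
\eqref{e:box}, $(S_j)$ holds on the resulting products. Suppose instead that the next
condition is $(U_{j-1})$. Fix $x_0\in\cX$, and use $(U_j)$ to cut $\cY$ into $n^u_j$
sets on which $y_{[j-1]}(x_0,\cdot)$ varies by at most $r'_{j-1}/2$. Again
\eqref{e:box} gives the condition. In both cases the pieces are products and inherit
the earlier conditions.

At the end, $(U_0)$ gives the bound on $\sB_W-\sB_{\widetilde W}$. We also have
$\mathsf m\le C_T\rho$, and the chain has at most $C_T\log(1/\rho)$ steps. The bound
on $\sT_W-\sT_{\widetilde W}$ follows from Lemma~\ref{l:chain}, \eqref{e:leaf} and
$(S_p)$.

\noindent\textbf{Step 3}: counting. Each $\theta_j$ takes at most $CT$ values, and
$\theta_1\cdots\theta_p\ge e^{-CT}\rho$. By \eqref{e:pieces}, the total number of
products over all types is at most
\[
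C_T\,\rho^{-s}\sum_{p\ge1}\Big(CT\sum_{a\in\mathcal Z}\Phi^s_T(a)\Big)^p .
\]
The series converges for large $T$ by Lemma~\ref{l:pressure}.
\end{proof}

\subsection{Proof of Proposition~\ref{p:upper}}
We prove the bound with $\mathcal O(\eps)$ in place of $\eps$. Put $E=2+|\lambda|$
and $s=\delta(V_0)+\eps$. Use \eqref{e:split} for $L=L_\lambda$, with
$\Lambda=E^{1+\eps}$ and $b=\kappa^{-1/2}$. Here $\mathcal O(E^{-\infty})$ means
$\mathcal O(E^{-N})$ for any prescribed $N$, provided $M$ is large enough.

We have $\|L\|_{L^2}\le C_0$ for some $C_0\ge1$. Under \eqref{e:forbidden}, the
gradient of the phase in \eqref{e:entry} is at least
$\mathsf p-\kappa\mathsf q\ge c\mathsf f$. The higher derivatives of the phase are
$\mathcal O(\mathsf f)$, and $\partial^\alpha\mathsf w=\mathcal O(E^{|\alpha|})$.
Integration by parts bounds the entry by $C_N(E/\mathsf f)^N$. Hence
$\|\cR\|_{\tr}=\mathcal O(E^{-\infty})$ for each $m$.

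Fix a large $R$, and then $m$ such that $C_0\|\cN\|_\cH\le(4R)^{-2}$. By
\eqref{e:fred}, the function $F(w)=\det^\flat(I-wL)$ is holomorphic near
$\{|w|\le R\}$, and
\begin{equation}\label{e:crude}
\log|F(w)|\le C\Lambda^d,\qquad |w|\le R .
\end{equation}
Its zeros are the reciprocals of the eigenvalues of $L$ on $\cH$, with algebraic
multiplicity. It is holomorphic in $\lambda$, so $F(1)=D_V(\lambda)$ by
\eqref{e:identity}. Since $|\tr^\flat L^j|\le C^j$, we have $|\log F|\le1$ on a
disc independent of $E$ and $R$. By Lemma~\ref{l:zeros}, with $R$ so large that we
may take $\theta=\eps$, it is enough to show the following for large $E$: the number
$Z$ of eigenvalues of $L$ of modulus greater than $1/R$ is at most
$CE^{s+\mathcal O(\eps)}$.

Let $\rho=E^{-1-2\eps}$ and $k=\lceil\log\rho/\log\kappa\rceil$. We claim that
\begin{equation}\label{e:rank}
\Pi_0L^k\Pi_0=(\text{an operator of rank at most }C\rho^{-s}E^{d\eps})
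+\mathcal O(E^{-\infty}).
\end{equation}
An entry of $L^k$ is a sum of at most $E^C$ integrals \eqref{e:entry} over chains of
$k$ steps. Here $\mathsf w=e^{i\lambda\sT}\mathsf w_0$, and
$|\partial^\alpha\mathsf w_0|\le C_\alpha k^{|\alpha|}$ by Lemma~\ref{l:chain}.
Extend such a chain in both directions along the $V_0$-orbits of its end centres.
The orbit following the extension passes through $C\eps_0^2\BB\subset\eps_0\BB$. It
therefore has a leaf $W\in\mathcal W$ in the first chart. For fixed $y'$,
Lemma~\ref{l:chain} and \eqref{e:leaf} give
\[
|\sB-\sB_W|\le C\rho,\qquad \osc_{\BB^s}(\sT-\sT_W)\le Ck\rho,\qquad
\osc_{\BB^s}\sA\le C\rho .
\]

Consider a product $\cX\times\cY$ from Lemma~\ref{l:partition}. Among the pairs
(chain, $y'$) with leaf in $\cY$ choose one, if there is any, and call its functions
$\sB_0(x),\sT_0(x)$. For any other such pair there is a constant $t=\mathcal O(k)$
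such that, for $|\zeta|,|\zeta'|\le\Lambda$,
\[
\Theta:=\eta\cdot(\sB-\sB_0)+\lambda(\sT-\sT_0-t)-\xi'\cdot(\sA-\sA(0,y'))
=\mathcal O(E^{-\eps})\qquad\text{on }\cX .
\]
The integrand in \eqref{e:entry} is
$e^{i(\xi\cdot x+\eta\cdot\sB_0+\lambda\sT_0)}e^{i\Theta}\mathsf w_0$ times a factor
$\mathcal O(E^C)$ independent of $x$ and $\zeta$. On $\cX$, replace $e^{i\Theta}$ by
its Taylor polynomial of degree $N$. The error is $\mathcal O(E^{C-\eps N})$.

After multiplication by $\mathsf w_0$, this Taylor polynomial is a polynomial of
degree at most $N$ in $\eta$. Its coefficients are smooth compactly supported
functions of $x$ on \emph{all} of $\BB^s$, with derivatives bounded by
$C_\alpha E^{3N}k^{|\alpha|}$. Truncating their Fourier series at $|\nu|\le E^\eps$
costs $\mathcal O(E^{-\infty})$. Now sum over the products and the chains, and
integrate in $y'$. As $N$ is arbitrary, every row of $\Pi_0L^k\Pi_0$ lies within
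$\mathcal O(E^{-\infty})$ of the span of the vectors
\[
(\xi,\eta)\mapsto\eta^\alpha\int_\cX
e^{i((\xi+\nu)\cdot x+\eta\cdot\sB_0(x)+\lambda\sT_0(x))}\,dx,
\qquad|\alpha|\le N,\quad|\nu|\le E^\eps,
\]
taken over all initial charts and all products. The matrix has size
$\mathcal O(\Lambda^d)$, so \eqref{e:rank} follows.

Since $\cN$ lowers the level, $\Pi_0\cN^j\Pi_0=0$ for $j\ge1$. Hence
$\Pi_0(\cN+L_0)^k\Pi_0=L_0^k$, and \eqref{e:rank} also holds for $L_0^k$. For the same
reason, $(\cN+L_0)^{2k}$ is a sum of $\mathcal O(k^2)$ terms
$\cN^{j_1}L_0^{j_2}\cN^{j_3}$. Those with $j_2<k$ have norm at most $(4R)^{-2k}$, and
the others contain the factor $L_0^k$. So for large $E$, the operator $L^{2k}$ is
within $(2R)^{-2k}$ of an operator of rank $r\le Ck^2\rho^{-s}E^{d\eps}$.

On the $Z$-dimensional spectral subspace, the modulus of the determinant of $L^{2k}$
is the product of its singular values. This gives $R^{-Z}\le(CR)^{r}(2R)^{-Z}$. Thus
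$Z\le Cr$, as required. \qed

\section{An absorbing model}\label{s:model}

In this section $V=V_0$, and $\mu$ is ergodic with $h=h(\mu)>0$ and
$\delta=\delta(\mu)$. We fix $A_1>\chi^s(\mu)-h/2$, a small $\eps>0$ and an integer
$M\ge2$, and let $E\to\infty$. Constants may depend on everything except $E$. The
constants in exponents $E^{\mathcal O(\eps)}$ depend only on $V$ and $\mu$.

\subsection{Construction}\label{s:construction}
Take the alphabet of Lemma~\ref{l:horse} and put $\ell=\lfloor c_0\log E\rfloor$. We
use integers $P_0\ll P_1\ll P$. These and $c_0>0$ are independent of $E$, and are
chosen in the order $c_0,P_0,P_1,P$. A \emph{period word} is
\[
\omega=*^{m_0+1}\omega_1*^{m_0+2}\omega_2\ \cdots\ *^{m_0+P}\omega_P,
\qquad\omega_j\in\cA^\ell .
\]
The first $P_1$ and the last $P_1$ blocks $\omega_j$ are \emph{frozen}, that is, equal
to a fixed word. The other blocks are \emph{free}. The first $P_0$ free blocks form
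the \emph{input} $i(\omega)$, and the last $P_0$ form the \emph{output} $o(\omega)$.
Each takes $r=(\#\cA)^{\ell P_0}$ values, and we choose $P_0$ so that $r\ge E^d$.

Let $\Omega$ be the set of period words, and let $\Gamma\subset K$ be the union of the
orbits of their bi-infinite concatenations. A run of $*$'s determines the position in
the period. So for large $E$, a sequence is such a concatenation as soon as each of its
subwords of length $3\ell$ occurs in one.

For free $j$ and $a\in\cA^\ell$, let $\Gamma_{j,a}\subset\Gamma\cap\Sigma'$ be the set
of points where a block $\omega_j=a$ begins. Let $\Gamma_0$, the \emph{gate}, be the
set where a period word begins. Put $\rho_0=e^{-C_1\ell}$, with $C_1$ large and
depending only on the alphabet. Part 3 of Lemma~\ref{l:horse} has two consequences.

\noindent(a) The sets $\Gamma_{j,a}$, $\Gamma_0$ and the rest of $\Gamma\cap\Sigma$ are
at mutual distance at least $10\rho_0$.

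\noindent(b) Consider an orbit of a vector field which is $\rho_0$-close to $V$ in
$C^0$. If all its crossings of $\Sigma'$ are within $10\rho_0$ of $\Gamma$, then it
shadows a concatenation of period words. Indeed, the points of $\Gamma$ near successive
points of the orbit have codes which agree on windows of length $3\ell$.

We choose $c_0$ so that $\rho_0^{-M}\le E^\eps$ and $(\#\cA)^\ell\le E^\eps$. Take
functions $p_{j,a},g_0\in C^\infty(\Sigma;[0,1])$ with derivatives
$\mathcal O(\rho_0^{-|\alpha|})$ as follows. The function $p_{j,a}$ equals $1$ within
$\rho_0$ of $\Gamma_{j,a}$ and is supported within $2\rho_0$ of it. The function $g_0$
vanishes within $2\rho_0$ of $\Gamma_0$ and of every $\Gamma_{j,a}$, and at the points
of $\Sigma'$ farther than $10\rho_0$ from $\Gamma$. It equals $1$ near
$\partial\Sigma$, and within $\rho_0$ of the rest of $\Gamma\cap\Sigma$.

\smallsection{The random flow}
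Let $u_{j,a},v_{j,a}\in\RR^d$ and $\theta_{j,a}\in\RR/2\pi\ZZ$ be independent random
variables. The $\theta_{j,a}$ are uniform. The vectors $E^{2\eps}u_{j,a}$ and
$E^{2\eps}v_{j,a}$ have a fixed smooth compactly supported density. Use flow box
coordinates $(z,t)\in\Sigma\times(-t_0/2,t_0/2)$, in which $V=\partial_t$. Fix
$\psi_\pm\ge0$ of integral $1$, smooth and compactly supported in
$\{0<\pm t<t_0/2\}$. Put
\begin{equation}\label{e:random}
V_u=V+\psi_-(t)\sum_{j,a}p_{j,a}(z)\,u_{j,a}\cdot\partial_z,\qquad
f_v=1+\psi_+(t)\sum_{j,a}p_{j,a}(z)\,v_{j,a}\cdot z .
\end{equation}
Both $V_u-V$ and $f_v-1$ are $\mathcal O(E^{-\eps})$ in $C^M$.

The orbits in $\Gamma$ have continuations for $V_u$, at distance
$\mathcal O(E^{-2\eps})\ll\rho_0$. Along them the flow of $V_u/f_v$ differs from that
of $V$ only at the beginning of a free block $\omega_j=a$. There the point is
translated by $u_{j,a}$, and then delayed by the time $v_{j,a}\cdot z$.

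\smallsection{The weight}
For $a\in\cA^\ell$, let $m(a)$ be the value of $e^{A_1t}|\det d\varphi_t|_{E_s}|$ along
some segment of $\Gamma$ with code $a$, where $t$ is its duration. Put
\[
c_{j,a}=e^{i\theta_{j,a}}\,\frac{\min m}{2m(a)},\qquad
c_\omega=\prod_{j\text{ free}}c_{j,\omega_j}.
\]
Divide the gate of $V_u$ into parts according to the output $o$ of the preceding word
and the input $i$ of the following word. Two orbits through different parts become
$\rho_0$-separated within time $C(P_0+P_1)\ell$. So the parts are at mutual distance at
least $E^{-C_2}$, where $C_2$ is independent of $P$. Take cutoffs $p^{io}$, equal to
$1$ on these parts, with disjoint supports inside $\{g_0=0\}$ near $\Gamma_0$, and with
derivatives $\mathcal O(E^{C_2|\alpha|})$. Put $\upsilon=E^{-MC_2}$. For an
$r\times r$ matrix $Q$ with $|Q_{io}|\le\upsilon$ define
\[
g_Q=g_0+\sum_{j,a}c_{j,a}p_{j,a}+\sum_{i,o}Q_{io}p^{io}.
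\]
The three summands have disjoint supports, and hence
\begin{equation}\label{e:g}
\begin{gathered}
g_Q(\Sigma)\subset[0,1]\cup\{|w|\le\tfrac12\},\qquad g_Q=1\text{ near }\partial\Sigma,\\
|\partial^\alpha g_Q|\le C\rho_0^{-|\alpha|}\quad\text{for }|\alpha|\le M .
\end{gathered}
\end{equation}

For $f:X\to\CC$ and $g:\Sigma\to\CC$ put, where the series converges,
\begin{equation}\label{e:cD}
\cD(\lambda;f,g)=\exp\bigg(-\sum_\gamma\frac{T_\gamma^\#}{T_\gamma}\,
\frac{e^{i\lambda\int_\gamma f}}{|\det(I-\mathcal P_\gamma)|}
\prod_{z\in\gamma\cap\Sigma}g(z)\bigg).
\end{equation}
The sum is over the closed orbits of $V_u$ in $K_{V_u}$, and crossings are counted with
multiplicity. For smooth positive $f$ we have $\cD(\lambda;f,1)=D_{V_u/f}(\lambda)$.
The result of this section is

\begin{prop}\label{p:model}
For suitable $P_1$ and $P$ there is $c>0$ such that the following holds for large $E$
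and each $E'\in[E,2E]$. With probability at least $c$ there is a matrix $Q$ with
$|Q_{io}|\le\upsilon r^{-3}$, for which $\cD(\cdot\,;f_v,g_Q)$ is entire and
\[
\log|\cD(E'-iA_1;f_v,g_Q)|\ge E^{\delta-\mathcal O(\eps)} .
\]
\end{prop}

\subsection{Singular values of one period}
Let $\gamma_\omega$ be the closed orbit of $V_u$ with code $\omega^\infty$. Let
$z_j(\omega)\in\Sigma$ be the point where it begins block $j$; this point depends on
$u$ only. Put
\[
a_\omega=\frac{e^{i\lambda\int_{\gamma_\omega}f_v}}{|\det(I-\mathcal P_{\gamma_\omega})|},
\qquad
\int_{\gamma_\omega}f_v=T_{\gamma_\omega}+\sum_{j\text{ free}}v_{j,\omega_j}\cdot z_j(\omega).
\]
In this subsection $\lambda=E'-iA_1$. Define the $r\times r$ matrix
\[
G_{oi}=\sum_{\omega:\ o(\omega)=o,\ i(\omega)=i}c_\omega a_\omega .
\]
For $u=v=0$, bounded distortion gives $|a_\omega|\asymp\prod_jm(\omega_j)$, since the
number of blocks is fixed. By Lemma~\ref{l:chain}, the perturbation changes
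$\log|a_\omega|$ by $\mathcal O(E^{-2\eps}\log E)$. Hence there is a deterministic $S$
with
\begin{equation}\label{e:S}
|c_\omega a_\omega|^2\asymp S/\#\Omega\qquad\text{for all }\omega\in\Omega .
\end{equation}
By parts 1 and 2 of Lemma~\ref{l:horse}, each free block contributes to $S$ the factor
\[
(\#\cA)^\ell(\min m)^2\ge
c\exp\big(\ell T(h+2A_1-2\chi^s(\mu)-C'\eps)\big),
\]
where $C'$ is independent of $\eps$. For small $\eps$ this is at least a positive power
of $E$. Thus $S$ exceeds any given power of $E$ when $P$ is large compared with $P_1$.

\begin{lemm}\label{l:singular}
With probability at least $c>0$, the matrix $G$ has at least
$E^{\delta-\mathcal O(\eps)}$ singular values greater than $c(S/r)^{1/2}$.
\end{lemm}

\begin{proof}
Averaging in $\theta$ gives $\EE\tr G^*G\asymp S$. A product
$c_{\omega^1}\bar c_{\omega^2}c_{\omega^3}\bar c_{\omega^4}$ has mean zero unless
\begin{equation}\label{e:pairing}
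\{\omega_j^1,\omega_j^3\}=\{\omega_j^2,\omega_j^4\}\quad\text{as multisets, for all }j .
\end{equation}
Given $\omega^1$ and $\omega^3$, this leaves at most $2^P$ choices for
$(\omega^2,\omega^4)$. So $\EE(\tr G^*G)^2\le CS^2$. By the Paley--Zygmund inequality,
$\tr G^*G\ge cS$ with probability at least $c$. We will show that
\begin{equation}\label{e:fourth}
\EE\tr\big((G^*G)^2\big)\le S^2E^{-\delta+\mathcal O(\eps)} .
\end{equation}
By Markov's inequality, with probability at least $c/2$ we then have both
$\tr G^*G\ge cS$ and $\tr((G^*G)^2)\le S^2E^{-\delta+\mathcal O(\eps)}$. The eigenvalues
of $G^*G$ above $cS/(2r)$ add up to at least $cS/2$, and Cauchy--Schwarz bounds their
number from below as claimed.

To prove \eqref{e:fourth}, expand the trace as a sum over quadruples. These satisfy
$o(\omega^2)=o(\omega^1)$ and $i(\omega^2)=i(\omega^3)$, and we may assume
\eqref{e:pairing}. Put $\rho=E^{-1+3\eps}$. Suppose that $\omega_j^1\ne\omega_j^3$, and
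let $\nu\in\{1,3\}$ be such that $\omega^2_j=\omega^\nu_j$. The variable
$v=v_{j,\omega^2_j}$ enters the term only through the factor
\[
\exp\big(i\lambda\,v\cdot z_j(\omega^\nu)-i\bar\lambda\,v\cdot z_j(\omega^2)\big).
\]
Its mean in $v$ is $\mathcal O(E^{-\infty})$ unless
$|z_j(\omega^\nu)-z_j(\omega^2)|\le\rho$. By \eqref{e:S}, it is enough to bound the
probability of these inequalities for each of the $2^P$ choices. Here $u$ is random,
and $\omega^1,\omega^3$ are independent and uniform in $\Omega$.

The words $\omega^1,\omega^3$ have the same input or the same output with probability
at most $2E^{-d}$. Otherwise, look at the indices where they differ. At the first one
$\omega^2$ agrees with $\omega^3$, and at the last one it agrees with $\omega^1$. So
there are two consecutive such indices $j<j'$ with $\omega^2_j=\omega^3_j$ and
$\omega^2_{j'}=\omega^1_{j'}$. We need
\begin{equation}\label{e:two}
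|z_{j'}(\omega^1)-z_{j'}(\omega^2)|\le\rho,\qquad
|z_j(\omega^3)-z_j(\omega^2)|\le\rho .
\end{equation}
Fix $j,j'$ and put $t=(j'-j)\ell T$. The probability that $\omega^1$ and $\omega^3$
agree strictly between $j$ and $j'$ is at most $E^\eps e^{-(h-\eps)t}$. This suffices
when $t\ge(2d/h)\log E$. So assume that $t<(2d/h)\log E$, and fix the words.

Condition on all translations except $u'=u_{j,\omega^1_j}$ and
$u''=u_{j',\omega^3_{j'}}$. Among $\omega^1,\omega^2,\omega^3$, the first of these
affects only $\omega^1$ and the second only $\omega^3$. Hence the two events in
\eqref{e:two} are independent.

Consider the map $\Xi:u'\mapsto z_{j'}(\omega^1)$. It has bounded derivatives of all
orders by Lemma~\ref{l:chain}. Let $\mathcal M$ be the differential of the return map
of $\gamma_{\omega^1}$ at $z_j(\omega^1)$. The derivative of $z_j(\omega^1)$ in $u'$ is
$(I-\mathcal M)^{-1}$, which is close to the identity on the stable space. Composing
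with the flow from $j$ to $j'$ and using part 2 of Lemma~\ref{l:horse}, we get
\[
\|\wedge^kd\Xi\|\ge\Delta_k:=E^{-\mathcal O(\eps)}e^{-(\chi_1^s+\dots+\chi_k^s)t},
\qquad 1\le k\le d_s .
\]
Since $|u'|\le CE^{-2\eps}$, we may replace $\Xi$ by a Taylor polynomial of bounded
degree, with a $C^1$ error much smaller than $\rho$ and $\Delta_k$. At each point some
$k\times k$ minor of $d\Xi$ has modulus at least $c\Delta_k$. For a given minor, freeze
the other $d-k$ variables and apply the area formula. B\'ezout's theorem bounds the
number of nondegenerate preimages. We find that the preimage of a ball of radius
$2\rho$ has measure at most $C\rho^k/\Delta_k$. The density of $u'$ is
$\mathcal O(E^{2d\eps})$. Minimizing over $k$, the first event in \eqref{e:two} has
probability at most
\[
E^{\mathcal O(\eps)}\prod_{i=1}^{d_s}\min(1,\rho e^{\chi_i^st}).
\]

For the second event, consider the point of $\gamma_{\omega^3}$ just before the
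translation by $u''$, and let $\mathcal M$ now be the differential of the return map
there. The derivative of that point in $u''$ is $-(I-\mathcal M^{-1})^{-1}$, which is
close to $-I$ on the unstable space. Flowing backwards from $j'$ to $j$, we get the
same bound with the exponents $\chi^u_i$.

Finally, $\min(1,y)\le y^\alpha$ for $0\le\alpha\le1$. So the total probability is at
most
\[
E^{\mathcal O(\eps)}e^{-ht}\prod_{i=1}^d\min(1,\rho e^{\chi_it})
\le E^{\mathcal O(\eps)}\rho^\delta e^{(\chi(\mu,\delta)-h)t}
=E^{-\delta+\mathcal O(\eps)} .
\]
This proves \eqref{e:fourth}.
\end{proof}

\subsection{Proof of Proposition~\ref{p:model}}
Put $\varrho=r^{-3}E^{-4d-3}$, and fix a point $z_*\in\Gamma_0$ with its chart. For each
$\omega$ take a chain from this chart to itself, centred at the crossings of $\Sigma'$.
In the halves of the frozen stretches next to the gate we use the $V$-orbit of $z_*$.
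Elsewhere we use the $V$-orbit of $\omega^\infty$. Choose $P_1$ so that each of these
halves has at least $k'$ steps, where $\kappa^{k'}\le\varrho^2$. Then choose $P$ so that
\begin{equation}\label{e:P}
S\ge r^8\upsilon^{-2}.
\end{equation}

Insert the translations and delays of \eqref{e:random} into the chain, and let
$\sA,\sB,\sT$ be the resulting functions of $(x,y')$. By Lemma~\ref{l:chain}, $\sB$ is
within $2\varrho^2$ of the graph of the leaf of $z_*$. That graph is
$\mathcal O(|x|^2)$ by the choice of chart. The same holds for $\sA$ and the unstable
manifold of $z_*$. All derivatives of $\sA,\sB$ are bounded, so by interpolation
\begin{equation}\label{e:flat}
\varrho^{-1}(\sA,\sB)(\varrho x,\varrho y')=\mathcal O(\varrho)
\quad\text{in }C^\infty(\BB).
\end{equation}

Let $\psi_0(x,y')=\psi_s(x)\psi_u(y')\in C_c^\infty(\operatorname{int}\BB)$ be equal to
$1$ near $0$. Let $L_\omega$ be the branch operator with cross form \eqref{e:flat} and
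weight $\psi_0\,e^{i\lambda\sT(\varrho x,\varrho y')}$. For
$\lambda=E'+\mathcal O(1)$, Lemma~\ref{l:chain} shows that its amplitude in
\eqref{e:entry} is
\begin{equation}\label{e:amp}
\mathsf w=a_\omega\psi_0\,(1+\mathcal O(\varrho E^2))\quad\text{in }C^\infty(\BB).
\end{equation}
Define the $r\times r$ matrix of operators
\[
L_{i'i}=\sum_{\omega:\ i(\omega)=i}Q_{i'o(\omega)}c_\omega L_\omega .
\]
By (a) and (b) in \S\ref{s:construction}, a closed orbit contributes to
$\cD(\lambda;f_v,g_Q)$ only if it is coded by a cyclic sequence of period words, and
this coding is one-to-one. Such an orbit receives a factor $c_\omega$ for each word, and
a factor $Q_{io}$ at each passage through the gate. It passes the gate where $\psi_0=1$.
Hence $\cD(\lambda;f_v,g_Q)=\det^\flat(I-L)$ for $\Im\lambda\gg1$.

Apply Lemma~\ref{l:split} with $\Lambda=E$ and $b=E^{1/2}$. Under \eqref{e:forbidden} we
have $\mathsf p\ge\mathsf f^{1/2}$ and $\varrho\mathsf q\ll\mathsf p$. So by
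\eqref{e:flat}, the entries \eqref{e:entry} are $\mathcal O(\mathsf f^{-\infty})$.
Taking $m$ large in \eqref{e:fred} continues $\cD$ to any bounded set of $\lambda$, so
$\cD$ is entire.

Now let $\lambda=E'-iA_1$. The numbers $\#\Omega$, $|a_\omega|$ and $\|L\|_{L^2}$ are
bounded by a power of $E$. Therefore $\|\cR\|_{\tr}=\mathcal O(E^{-\infty})$, and
$\|\cN\|_\cH$ is smaller than any given negative power of $E$ when $m$ is large.

Let $\mathsf K$ be the level $0$ block of \eqref{e:entry} for $\sA=\sB=0$ and
$\mathsf w=\psi_0$. Its entries are $(2\pi)^{-d}\hat\psi_s(-\xi)\hat\psi_u(\eta')$. So
it has rank one, $\|\mathsf K\|\le CE^d$, and $\tr\mathsf K=1+o(1)$. By \eqref{e:flat}
and \eqref{e:amp},
\[
L_0=(QG)\otimes\mathsf K+(Q\otimes I)\mathcal E .
\]
The matrix $\mathcal E$ has size $\mathcal O(rE^d)$ and does not depend on $Q$. Each of
its entries has the form $\sum_\omega c_\omega a_\omega e_\omega$, with
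$e_\omega=\mathcal O(\varrho E^2)$ independent of $\theta$. The $c_\omega$ are
orthogonal as functions of $\theta$, so each entry has mean modulus
$\mathcal O(\varrho E^2S^{1/2})$. Hence, with probability $1-o(1)$,
\[
\|\mathcal E\|_{\tr}\le\varrho\,r^2E^{2d+3}S^{1/2}.
\]

Suppose that this bound and the conclusion of Lemma~\ref{l:singular} both hold. Then
there is $Q$ with $\|Q\|\le C(r/S)^{1/2}$ and $QG=-\Pi$, where $\Pi$ is an orthogonal
projection of rank $r'\ge E^{\delta-\mathcal O(\eps)}$. By \eqref{e:P},
$|Q_{io}|\le\upsilon r^{-3}$. By the choice of $\varrho$,
\[
I-(I-\cN)^{-1}(L_0+\cR)=I+\Pi\otimes\mathsf K+\mathcal O(E^{-2d})
\quad\text{in trace norm}.
\]
The inverse of $I+\Pi\otimes\mathsf K$ is $I-\Pi\otimes\mathsf K/(1+\tr\mathsf K)$,
which has norm $\mathcal O(E^d)$. So \eqref{e:fred} gives
\[
\cD(E'-iA_1;f_v,g_Q)=(1+\tr\mathsf K)^{r'}(1+o(1)),
\]
and the proposition follows. \qed

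\section{Proof of the main theorem}\label{s:proof}

For large $B$ we have $|D_V(E+iB)|\ge1/2$ for all real $E$. So part 1 of the theorem
follows from Proposition~\ref{p:upper} and Jensen's formula. For part 2 we first prove
a density statement.

\begin{prop}\label{p:dense}
Let $V\in\cV$, let $\mu$ be ergodic with $\delta(\mu)=\delta(V)=\delta$, and let
$A>\chi^s(\mu)-h(\mu)/2$ and $s<\delta$. Then every $C^\infty$ neighbourhood of $V$
contains, for each large $E$, a vector field with $N_A(3E)\ge E^{1+s}$.
\end{prop}

\begin{proof}
Take $V_0=V$ and $\chi^s(\mu)-h(\mu)/2<A_1<A$. Note that $A_1>0$ by Ruelle's
inequality. For $E'\in[E,2E]$ put $\lambda_0=E'+iB$. We fix $B>1$, depending only on $V$
and $\psi_+$, so that for large $E$ the series in \eqref{e:cD} is absolutely bounded by
$1$ whenever
\begin{equation}\label{e:trivial}
|\lambda-\lambda_0|\le1,\qquad|g|\le1,\qquad\Re f\ge\tfrac12,\qquad
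|\Im f|\le4\pi\max\psi_+/E .
\end{equation}
Fix radii $B+A_1=R_1<R_2<\dots<R_9=B+A$, and then a small $\eps$. Take $M$ so large that
the given neighbourhood contains a $C^M$ neighbourhood of $V$, and that
Proposition~\ref{p:upper} applies for $|\Im\lambda|\le2B+A$. We use the construction of
\S\ref{s:model}.

For a function $F=\sum_jF_j(\lambda-\lambda_0)^j$ with $|F|\le e$ on
$\{|\lambda-\lambda_0|\le1\}$, and for $J\ge1$, put
\[
\beta_J(F):=\sup_{j\ge J}\frac1j\log\frac{|F_j|}e\le0 .
\]
By \eqref{e:trivial} this applies to all the determinants below. Let $1<R<R'$. Summing
the series, and using Cauchy's estimates, we get
\begin{gather}
\beta_J(F)\le-\log R'\quad\Longrightarrow\quad
\log|F|\le CJ\ \text{ on }\{|\lambda-\lambda_0|\le R\},\label{e:b1}\\
\log|F|\le J\log(R'/R)\ \text{ on }\{|\lambda-\lambda_0|\le R'\}\quad\Longrightarrow\quad
\beta_J(F)\le-\log R .\label{e:b2}
\end{gather}
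Holomorphy on the disc is part of the conclusion in \eqref{e:b1}, and part of the
hypothesis in \eqref{e:b2}. If $F$ depends holomorphically on a parameter, then
$\beta_J(F)$ is bounded by its Poisson integral, because this is true of each
$\log|F_j|$.

Fix $E'$, and fix $(u,v,\theta)$ in the event of Proposition~\ref{p:model}, with matrix
$Q_0$. By \eqref{e:b1} there is a deterministic $J=E^{\delta-\mathcal O(\eps)}$ such
that
\[
\beta_J(\cD(\cdot\,;f_v,g_{Q_0}))>-\log R_2 .
\]

\noindent\textbf{Step 1}: a matrix independent of $E'$. Let $Q$ be uniformly distributed
on the torus $\{|Q_{io}|=\upsilon\}$. The Poisson kernel of this torus at $Q_0$ is at
least $((1-r^{-3})/(1+r^{-3}))^{r^2}=1-o(1)$. Since $\beta_J\le0$, for large $E$ we
obtain
\[
\EE_Q\,\beta_J(\cD(\cdot\,;f_v,g_Q))\ge-\log R_3 .
\]

\noindent\textbf{Step 2}: a weight of modulus one. For $|w|<1$ put
\[
g^w=\frac{w+g_Q}{1+\overline{g_Q}\,w}.
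\]
This is holomorphic in $w$, with $|g^w|\le1$ and $g^0=g_Q$. By \eqref{e:g} it extends
continuously to the points $w=e^{i\vartheta}$, $|\vartheta|<\pi$, where
\[
g^w=e^{i\Psi},\qquad\Psi=\vartheta+2\arg(1+e^{-i\vartheta}g_Q).
\]
Here $\Re(1+e^{-i\vartheta}g_Q)>0$ and $\arg$ is the principal value. The function $\Psi$
is real and smooth, and $|\Psi|\le2\pi$. It vanishes where $g_Q=1$, in particular near
$\partial\Sigma$.

Let $\vartheta$ be uniformly distributed. The sub-mean inequality at $w=0$ gives
\[
\EE_{Q,\vartheta}\,\beta_J(\cD(\cdot\,;f_v,e^{i\Psi}))\ge-\log R_3 .
\]
Since $\beta_J\le0$, Markov's inequality gives $c>0$ such that, with probability at
least $c$,
\begin{equation}\label{e:unimod}
\beta_J(\cD(\cdot\,;f_v,e^{i\Psi}))>-\log R_4,\qquad|\vartheta|\le\pi-c .
\end{equation}
For such $\vartheta$, \eqref{e:g} gives $\|\Psi\|_{C^M}\le C\rho_0^{-M}\le CE^\eps$.

\noindent\textbf{Step 3}: a real time change. Assume \eqref{e:unimod}. Put
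$\widetilde\Psi(z,t)=\psi_+(t)\Psi(z)\in C^\infty(X)$, and for complex $\tau$ with
$|\tau-1|\le1$ put
\[
F^\tau(\lambda)=\cD(\lambda;f_v+\tau\widetilde\Psi/E',1).
\]
The integral of $\widetilde\Psi$ over a closed orbit is the sum of $\Psi$ over its
crossings of $\Sigma$. Hence, near $\lambda_0$,
\begin{equation}\label{e:diag}
\cD(\lambda;f_v,e^{i\Psi})=F^{E'/\lambda}(\lambda).
\end{equation}
Let $J'=J/\log E$, and let $\rho_1>0$ be small depending only on the radii. We claim that
$\beta_{J'}(F^\tau)>-\log R_7$ for $\tau$ in a subset of $[1-\rho_1,1+\rho_1]$ of measure
at least $\rho_1$.

Suppose not. Apply Lemma~\ref{l:real} to $(j\log R_7)^{-1}\log(|F^\tau_j|/e)$ for each
$j\ge J'$. It gives $\beta_{J'}(F^\tau)\le-\log R_6$ for all complex $\tau$ with
$|\tau-1|\le\rho_1$. By \eqref{e:b1}, for these $\tau$ and for
$|\lambda-\lambda_0|\le R_5$ the function $F^\tau(\lambda)$ is jointly holomorphic and
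$\log|F^\tau(\lambda)|\le CJ'$. On that disc $E'/\lambda=1+\mathcal O(1/E)$. So the
function \eqref{e:diag} is holomorphic there and obeys the same bound. Since $J'=o(J)$,
\eqref{e:b2} now contradicts \eqref{e:unimod}. This proves the claim.

\noindent\textbf{Step 4}: zeros. For real $\tau$ we have $F^\tau=D_{V'}$, where
\begin{equation}\label{e:final}
V'=\frac{V_u}{f_v+\tau'\widetilde\Psi/E},\qquad\tau'=\tau E/E'\in[0,2].
\end{equation}
Moreover $V'-V=\mathcal O(E^{-\eps})$ in $C^M$. For $\tau$ as in the claim,
\eqref{e:b2} and Proposition~\ref{p:upper} give
\[
\max_{|\lambda-\lambda_0|\le R_8}\log|D_{V'}|\ge cJ',\qquad
\max_{|\lambda-\lambda_0|\le R_9}\log|D_{V'}|\le CE^{\delta+\eps}.
\]
Apply Lemma~\ref{l:zeros} with the radii $1,R_8,R_9$. It shows that $D_{V'}$ has at least
$E^{\delta-C'\eps}$ zeros in $\{|\lambda-\lambda_0|<R_9\}$, where $C'$ is independent of
$\eps$. This disc lies in $\{\Im\lambda>-A,\ |\Re\lambda|<3E\}$.

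Now let $\tau'$ be uniform in $[0,2]$. The law of $(u,v,\theta,Q,\vartheta,\tau')$, and
hence that of the vector field \eqref{e:final}, does not depend on $E'$. For each
$E'\in[E,2E]$ we have shown that, with probability at least $c>0$, we have
$|\vartheta|\le\pi-c$ and the disc about $E'+iB$ contains $E^{\delta-C'\eps}$ resonances
of $V'$. By Fubini's theorem, one realization has this property for a set of $E'$ of
measure at least $cE$. A given resonance lies in the disc only for $E'$ in an interval of
length $2R_9$. So this realization satisfies
$N_A(3E)\ge cE^{1+\delta-C'\eps}/(2R_9)$. It remains to take $\eps$ small.
\end{proof}

We can now finish the proof. The map $V\mapsto D_V$ is continuous for locally uniform
convergence. Indeed, this is clear from \eqref{e:D} and structural stability when
$\Im\lambda\gg1$, and it extends to $\CC$ by Proposition~\ref{p:upper} and Vitali's
theorem. By Hurwitz's theorem the sets
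\[
\mathcal U(A,s,k)=\{V\in\cV:\ N_A(E)>E^{1+s}\text{ for some }E>k\}
\]
are open, so their boundaries in $\cV$ are nowhere dense. Remove these boundaries for all
rational $A,s$ and all integers $k$. What remains is a residual set.

Let $V$ belong to it, and let $\mu$ be ergodic with $\delta(\mu)=\delta(V)$. Take rational
$A>\chi^s(\mu)-h(\mu)/2$ and $s<\delta(V)$. By Proposition~\ref{p:dense}, applied with a
slightly larger $s$, the field $V$ lies in the closure of $\mathcal U(A,s,k)$ for every
$k$. It therefore lies in $\mathcal U(A,s,k)$. Since $N_A$ increases with $A$, the upper
limit in \eqref{e:main} is at least $1+\delta(V)$ for all $A$ in the theorem. Part 1 gives
the opposite inequality. \qed

\appendix

\section{Estimates on long orbit segments}

\begin{proof}[Proof of Lemma~\ref{l:chain}]
Let $(\sA_i,\sB_i)$ be the cross forms of the steps. The orbit solves
\[
(x_{i+1},y_i)=(\sA_i,\sB_i)(x_i,y_{i+1})\quad(0\le i<k),\qquad x_0=x,\qquad y_k=\sg(x_k).
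\]
This is the fixed point equation of a $\kappa$-contraction in the maximum norm, which
gives existence and uniqueness. For constant $\sg$, the derivatives of the contraction are
bounded in that norm independently of $k$, and this stays true when translations are
inserted. The implicit function theorem gives the bounds on $z_i$, and hence those on
$\sT$.

For the Jacobian, write a variation with $\delta y_k=0$ as $\delta y_i=S_i\delta x_i$ and
$\delta x_{i+1}=M_i\delta x_i$. Then $S_k=0$ and
\[
M_i=(I-\partial_{y'}\sA_i\,S_{i+1})^{-1}\partial_x\sA_i,\qquad
S_i=\partial_x\sB_i+\partial_{y'}\sB_i\,S_{i+1}M_i .
\]
The off-diagonal blocks are small, so $S_{i+1}\mapsto S_i$ is a uniform contraction of the
unit ball. Thus $S_i$ and $M_i^{\pm1}$ have uniformly bounded derivatives. Since
$\log|\det\partial_x\sA|=\sum_i\log|\det M_i|$, part 1 follows.

If only $x$ changes, then $|\Delta y_k|\le|\Delta x_k|$. Suppose that
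$|\Delta y_{i+1}|\le|\Delta x_{i+1}|$. Then
\[
\max(|\Delta x_{i+1}|,|\Delta y_i|)\le\kappa\max(|\Delta x_i|,|\Delta x_{i+1}|),
\]
which forces the left side to be at most $\kappa|\Delta x_i|$. Backward induction gives the
first half of part 2. The second half is symmetric, starting from $\Delta x_0=0$.

For part 3 we use the following inequality for a $\kappa$-Lipschitz map $H$ with bounded
second derivatives:
\[
|H(a+b+c+e)-H(a+b)-H(a+c)+H(a)|\le\kappa|e|+C|b||c| .
\]
Increments at neighbouring indices are comparable, because steps are bi-Lipschitz. Applying
the inequality to the cross forms, we get
\[
|\Box x_{i+1}|,\ |\Box y_i|\le\kappa\max_j|\Box z_j|+C\mathsf m,\qquad i<k .
\]
The same bound holds for $\Box y_k$. Indeed, $\Box y_k$ is the sum of
$\Box(\tilde\sg\circ x_k)$ and of the increment of $\tilde\sg-\sg$ between $x_k(x,\sg)$ and
$x_k(\tilde x,\sg)$. Since $\Box x_0=0$, we conclude that
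$\max_j|\Box z_j|\le C\mathsf m$. Applying the same inequality to the duration of each step
gives the bound on $\Box\sT$.
\end{proof}

\section{Pressure and horseshoes}

\begin{proof}[Proof of Lemma~\ref{l:pressure}]
The $\sigma_i(z,t)$ are the singular values of the cocycle induced by $d\varphi_t$ on the
direct sum of $E_s$ and the dual of $E_u$. So $\Phi^s_t$ is submultiplicative \cite{Fa}. The
subadditive variational principle \cite{CFH}, applied to $\varphi_1$, states that
\begin{multline*}
\lim_{\eps\to0}\limsup_{T\to\infty}\frac1T\log\sup_{\mathcal Z}
\sum_{a\in\mathcal Z}\Phi^s_T(a)\\
=\sup_\mu\Big(h(\mu)+\lim_{T\to\infty}\frac1T\int\log\Phi^s_T\,d\mu\Big)=:\Pr(s).
\end{multline*}
Here $\mathcal Z$ runs over the $(T,\eps)$-separated subsets of $K$, and $\mu$ runs over
invariant probability measures.

Averaging along the flow, we may take $\mu$ flow invariant. The functional on the right is
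affine. It is upper semicontinuous, by subadditivity and because $\varphi_1|_K$ is
entropy-expansive \cite{Bo2}. So it attains its maximum at an ergodic measure, where it
equals $h(\mu)-\chi(\mu,s)$. The $\chi_i$ lie in a compact subset of $(0,\infty)$, so $\Pr$
is continuous and strictly decreasing. We have $\Pr(0)>0$, and Ruelle's inequality for
$\pm V_0$ gives $\Pr(d-1)\le0$. The zero of $\Pr$ is therefore the maximum in
\eqref{e:delta}.

Now let $s>\delta(V_0)$, so that $\Pr(s)<0$. Choose the points of $\mathcal Z$ one at a
time. Each new point maximizes $\Phi^s_T$ on the complement in $K$ of the open
$(T,\eps_1/2)$ Bowen balls about the earlier points. The resulting set is separated, which
gives the bound on the sum. Every $z\in K$ lies in one of these balls with a centre $a$ such
that $\Phi^s_T(a)\ge\Phi^s_T(z)$. For fixed $T$, the statement for nearby $V$ follows from
the continuity of $K_V$ and of its splitting.
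\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:horse}]
We follow \cite{Kat}, and \cite{Kal} for the cones. Take $\eps'\ll\eps$. Consider the
H\"older cocycles induced on the exterior powers of $E_s$ and of the dual of $E_u$, and let
$\chi$ be the top exponent of one of them. Almost everywhere there are an invariant splitting
$F_1\oplus F_2$ and a Lyapunov norm with the following properties. In time $t$, vectors in
$F_1$ are multiplied by at least $e^{(\chi-\eps')t}$, and vectors in $F_2$ by at most
$e^{(\chi-3\eps')t}$. The norm is equivalent to the Riemannian one, with a constant $C(z)$
satisfying $C(\varphi_tz)\le e^{\eps'|t|}C(z)$.

Choose a compact set $Z$ of positive measure on which these objects are continuous and
$C(z)$ is bounded. By the Brin--Katok theorem \cite{BK} we may also assume that, for some
small $\eps_1$ and all large $T$, the $(T,\eps_1)$ Bowen balls centred in $Z$ have measure at
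most $e^{-(h-\eps')T}$. Moving $Z$ along the flow, we may assume that the support of
$\mu|_Z$ contains a point of $\Sigma'$. Let $O$ be the ball of radius $\eps_2\ll\eps_1$ about
that point.

By the ergodic theorem, for large $T$ at least half of $Z\cap O$ returns to $Z\cap O$ at a
time in $[T,(1+\eps')T]$. Take a maximal $(T,\eps_1)$-separated set of such points. Keep those
whose return times lie in the most populated interval of length $\eps_2$, and call that time
$T$ from now on. We obtain at least $e^{(h-C\eps')T}$ segments, which are the letters. By the
shadowing lemma, each sequence of letters is followed by a unique orbit in $K$. After a time
shift of size $\mathcal O(\eps_2)$, its distance from a letter at time $t$ is at most
$C\eps_2e^{-c\min(t,T-t)}$, with constants independent of $T$.

Let $\alpha$ be the H\"older exponent of the cocycles, and suppose that $\eps'\ll c\alpha$.
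Both ends of a letter lie in $Z$. So, measured in the Lyapunov norms of the letter, the
time-one cocycles along the letter and along the shadowing orbit differ by
$\mathcal O(\eps_2^\alpha)$. At the junctions the splittings and the norms differ by $o(1)$ as
$\eps_2\to0$, by continuity on $Z$. Hence the cone $\{\|v_2\|\le\|v_1\|\}$ is strictly
preserved, and $\|v_1\|$ is multiplied by at least $e^{\chi-2\eps'}$ per unit time. This gives
part 2. There are finitely many letters, so these cone conditions persist under $C^1$ small
perturbations of the vector field.

Next we choose $*$. By separation, only $\mathcal O(T/\eps_1)$ letters are $\eps_1/4$-close
to a segment of a given closed orbit of length $\mathcal O(T)$. Take a letter $b$, and a letter
$b'$ which is not that close to any segment of the closed orbit of $b^\infty$. The closed orbit
of $(bbb')^\infty$ is primitive, since otherwise its part $b'$ would reappear inside its part
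$bb$. Replace the letters by words of length three, and $T$ by $3T$. Put $*=bbb'$, with closed
orbit $\gamma_*$. Let $\cA$ consist of the new letters which are not $\eps_1/4$-close to any
segment of $\gamma_*$. Then part 1 holds for large $T$.

In part 3, take $C$ so large that the two orbits stay very close during the time interval
$[-3NT,3NT]$. While the first orbit reads $*^{m_0}$, the second is near $\gamma_*$. So all the
letters which it completes during that time are $*$. If $m_0$ is large, then in the middle of
the run both orbits are as close to $\gamma_*$ as we wish. Since $\gamma_*$ is primitive, they
begin a letter there at nearly the same time.

Two close orbits which begin or end a letter at nearly the same time read the same letter,
because letters are separated and have nearly equal lengths. At the other end of that letter
they cross $\Sigma$ together, so time offsets do not accumulate. Induction in both directions
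gives part 3.
\end{proof}

\section{Two lemmas from complex analysis}\label{a:complex}

\begin{proof}[Proof of Lemma~\ref{l:zeros}]
Take $R_0'<R_0$ and $R_1<R_2''<R_2'<R_2$ such that
$\log(R_1/R_0')/\log(R_2''/R_0')\le\theta$. Let $w_j$ be the zeros of $F$ in $\{|w|<R_2'\}$,
and write $F=e^H\prod_j(1-w/w_j)$ there, with $H(0)=\log F(0)$.

On $\{|w|=R_2\}$ each factor $1-w/w_j$ has modulus at least $R_2/R_2'-1$. So the maximum
principle gives $\Re H\le Y+CZ$. Since $|w_j|\ge R_0$, we have $|H|\le1+CZ$ on
$\{|w|\le R_0'\}$. The Borel--Carath\'eodory theorem gives $|H|\le C(1+Z+Y)$ on
$\{|w|\le R_2''\}$. Now apply the three circles theorem to $H$, and note that the product has
modulus at most $e^{CZ}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:real}]
We may assume that $u\not\equiv-\infty$. Let $S\subset[-\rho,\rho]$ be the given set. By the
Riesz decomposition, $-u$ is a nonnegative harmonic function plus an integral of Green's
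functions $\mathcal G(\cdot,a)$ of the disc. It is enough to show, for each of these functions,
that its values on $\{|w|\le\rho\}$ are at least $1-C/\log(1/\rho)$ times its mean over $S$.

For harmonic functions, and for $|a|\ge\rho^{1/2}$, this follows from Harnack's inequality in
the disc of radius $\rho^{1/2}$. For $|a|<\rho^{1/2}$ put
$l=-\log\max(|a|,\rho)\ge\frac12\log(1/\rho)$. Then $\mathcal G(w,a)\ge l-C$ for $|w|\le\rho$.
Since $S$ has measure at least $\rho$, the mean of $\mathcal G(\cdot,a)$ over $S$ is at most
$l+C$.
\end{proof}

\end{document}
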